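\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\def\eps{{\varepsilon}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\bH{\mathbb{H}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cP{\mathcal{P}}
\def\cU{\mathcal{U}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Local equilibrium for hard balls in a long tube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hard balls collide elastically in a tube with a fixed periodic cross-section.
There is no noise. We prove that, for every initial law with extensive entropy,
the gas is close to local equilibrium at most places and times. The error is
small as soon as the density is small and many mean free times have passed,
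uniformly in the length of the tube. Thus the thermodynamic limit can be taken
first, at positive density. Under a priori bounds on large velocities and on the
number of collisions, we deduce the compressible Euler equations with no
relation between the density and the Knudsen number.
\end{abstract}

\maketitle

\section{Introduction}

The equations of fluid dynamics rest on the hypothesis of local equilibrium:
near a typical point of space and time, a large mechanical system looks like an
equilibrium system with some density, mean velocity and temperature. Deriving
this from Newton's laws has been the central difficulty of the subject since
Morrey \cite{M55}. The time in which equilibrium sets in must be controlled
independently of the size of the system. For this reason the ergodicity of a
fixed number of hard balls \cite{SC87,S13} does not settle the question.

The known results avoid the difficulty in one of three ways. The first is to add
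noise. Olla, Varadhan and Yau \cite{OVY93} derived the Euler equations for a
Hamiltonian gas with bounded velocities and a weak conservative noise. The noise
supplies the missing ergodic property, see also \cite{FFL94,LO96}.

The second way is to remove the interaction. For independent particles in a
periodic Lorentz gas, local equilibrium was proved by Dolgopyat and N\'andori
\cite{DN16} in a tube, and by N\'andori and Teolis \cite{NT20} in a rectangle.
These particles exchange no energy, so there is a local density but no local
temperature. Deterministic interacting systems are mentioned in \cite{NT20} as a
further goal.

The third way is to pass to a kinetic or stochastic model first, and to enlarge
the system afterwards. For hard spheres, the intermediate model is the Boltzmann
equation, derived by Lanford \cite{L75} for short times and by Deng, Hani and Ma
\cite{DHM24} for as long as its solution is regular (see \cite{DJW26} for smooth
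potentials). This leads to fluid equations \cite{DHM25}, but the size of the
system, measured in mean free paths, can only grow very slowly as the density
goes to zero. In a physical gas the density is fixed and the size is arbitrary.
We refer to \cite{PS26} for a recent discussion of the two regimes.

Here we study hard balls of fixed diameter in the tube
$(\R/L\Z)\times\T^{d-1}$, $d\ge2$. The planar case is a gas of disks on a
cylinder. There are $N=\eps L$ balls, so the mean free time is of order $1/\eps$.
The initial law is arbitrary, except that its relative entropy is at most $KN$.
We do not assume independence, closeness to equilibrium, or the existence of a
solution of any limit equation.

Our main result, Theorem \ref{thm:main}, says the following. Given $K$ and a
tolerance, fix $\eps$ small and $T$ large. Then for all large $N$, the local
statistics of the gas, averaged over the tube and over any $T$ mean free times,
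are within that tolerance of a mixture of Poisson--Maxwell states. Equivalently,
the initial conditions that fail to thermalize have measure at most $e^{-KN}$,
and $K$ can be as large as we please. To our knowledge, this is the first such
statement for the unperturbed hard ball dynamics, far from equilibrium, that is
uniform in the size of the system.

The result has limits. The cross-section is fixed. The error vanishes only as
$\eps\to0$, and we obtain no rate. Local equilibrium is proved unconditionally,
but to identify its parameters with the solution of the Euler equations
(Theorem \ref{thm:euler}) we assume two a priori bounds which we cannot verify.

The proof has two parts. First, we show that as $\eps\to0$, any fixed number of
balls behave like points on a line that scatter at random when they meet. This is
a statement about smooth initial laws, and the actual law at a late time may have
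arbitrary fine structure. However, the balls in a segment carry a bounded amount
of entropy each. So they can bias only a bounded number of scattering events
each, and this becomes negligible as $T$ grows. In the second part we apply this
observation both forward and backward in time. The two conclusions are compatible
only in equilibrium.

In Section \ref{sec:setup}, we define local equilibrium and state that it follows
from three hypotheses (H1)--(H3). Section \ref{sec:balls} contains the results
for hard balls. The abstract theorem is proved in Section \ref{sec:abs}. Section
\ref{sec:back} collects the facts about billiards that we need, and Section
\ref{sec:ver} verifies the hypotheses, the main one being (H2). The Euler
equations are treated in Section \ref{sec:euler}.

\section{Abstract setup}
\label{sec:setup}

\subsection{Interacting particle systems}

Let $d\ge2$ and $\T=\R/\Z$. A particle has a longitudinal coordinate $x$, which
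lies in $\R$ or in a circle $\R/N\Z$, a transversal coordinate $y\in\T^{d-1}$,
and a velocity $v=(u,v^\perp)\in\R\times\R^{d-1}$.

For every $\eps\in(0,1)$ we are given a deterministic flow of finitely many
identical particles, on the line and on each circle. It is defined almost
everywhere on a set of admissible configurations, and subsets of admissible
configurations are admissible. We always assume that the flow commutes with
translations in $x$, is reversed by $v\mapsto-v$, and preserves the Lebesgue
measure and $\sum|v_i|^2$. We also assume that as long as all longitudinal
distances exceed $\eps$, the configuration is admissible and moves freely:
$$
\dot x_i=u_i,\qquad \dot y_i=v_i^\perp/\eps,\qquad \dot v_i=0 .
$$

We put $N$ particles on $\R/N\Z$. Let $M$ be the standard Gaussian density on
$\R^d$ and
$$
\lambda_N=\big(N^{-1}dx\,dy\,M(v)\,dv\big)^{\otimes N}.
$$
We write $H(\cdot\,|\,\cdot)$ for relative entropy. An \emph{initial law} is a
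probability measure $P$ on admissible configurations, and
$H(P)=H(P|\lambda_N)$. The flow conserves $H(P)$.

\subsection{Local equilibrium}

Let $\Omega$ be the set of point measures on $\R\times\T^{d-1}\times\R^d$ with
finitely many points over each bounded $x$-interval. It is a Polish space when
tested against bounded continuous functions with bounded support in $x$. Let
$\tau_x\omega$ be the configuration $\omega$ seen from $x$. We identify the state
at time $t$ with its periodic extension $\omega_t\in\Omega$. The local statistics
of a trajectory are described by the probability measure
$$
\cL_T=\frac1{NT}\int_0^T\!\!\int_0^N\delta_{\tau_x\omega_t}\,dx\,dt .
$$

For $0\le f\in L^1(\R^d)$, let $\Pi_f$ be the law of the Poisson process with
intensity $f(v)\,dx\,dy\,dv$. A \emph{Maxwellian} is a function
$$
f(v)=\rho\,(2\pi\vartheta)^{-d/2}e^{-|v-U|^2/2\vartheta},\qquad
\rho\ge0,\quad U\in\R^d,\quad \vartheta>0 .
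$$
Let $\cG$ be the set of mixtures $\int\Pi_f\,\pi(df)$, where $\pi$ is a
probability measure on Maxwellians.

We say that {\bf local equilibrium} (LE) holds if the following is true. Take any
sequences $\eps_n\to0$, $N_n\to\infty$, $T_n\to\infty$, and any initial laws with
$\sup_n H(P_n)/N_n<\infty$. Then the random measures $\cL_{T_n}$ are tight, and
each of their limits in distribution belongs to $\cG$ almost surely. We stress
that no relation among $\eps_n$, $N_n$ and $T_n$ is required.

\begin{theorem}
\label{thm:abs}
The hypotheses (H1)--(H3) below imply (LE).
\end{theorem}

The hypotheses refer to an auxiliary Markov process. Let
$$
\bH=\{\alpha\in S^{d-1}:\alpha_1>0\},\qquad \sigma(d\alpha)=\alpha_1\,d\alpha ,
$$
and let $\cK$ be a Markov kernel on $\bH$. In the \emph{random collision
process}, finitely many points $(x,v)$ move on the line with $\dot x=u$. A
\emph{crossing} occurs when two of them have the same position. Their velocities
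can then be written as
\begin{equation}
\label{eq:pair}
v=\tfrac12(V+b\alpha),\quad v_*=\tfrac12(V-b\alpha),\qquad
V\in\R^d,\ b>0,\ \alpha\in\bH .
\end{equation}
At the crossing, $\alpha$ is replaced by a random $\alpha'$ with law
$\cK(\alpha,\cdot)$, while $V$ and $b$ are kept. Let $R^\ell$ be the law of this
process started from the restriction of $\Pi_M$ to $|x|\le\ell$. Here and below we
use the same notation for a configuration and for its image after forgetting the
transversal coordinates.

\begin{enumerate}
\item[(H1)] {\bf Finite speed of propagation.}
{\it For all $A,T\ge1$ there are $\ell_0,\eps_0>0$ with the following property.
Let $\ell\ge\ell_0$, $\eps\le\eps_0$ and $N\ge4\ell$. For almost every admissible
configuration on $\R/N\Z$ such that
\begin{equation}
\label{eq:good}
\sum_{|x_i|\le r}(1+|v_i|^2)\le Ar\quad\text{for all }r\ge\ell,
\end{equation}
the motion in the window $|x|<\ell/2$, $0\le t\le T$, is the same as if the
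particles starting in $[-\ell,\ell]$ were alone on the line.}

\item[(H2)] {\bf Random collision limit.}
{\it For every $\ell$, the crossings under $R^\ell$ almost surely involve one
pair at a time and do not accumulate. The deterministic flow on the line, started
from the restriction of $\Pi_M$ to $|x|\le\ell$, converges to $R^\ell$ as
$\eps\to0$, in the sense of finite dimensional distributions of the points
$(x,v)$.}

\item[(H3)] {\bf Irreducibility.}
{\it If $m,m'$ are $\sigma$-finite measures on $\bH$ and
$$
m(d\alpha)\,\cK(\alpha,d\alpha')=m'(d\alpha')\,\cK(\alpha',d\alpha),
$$
then $m=m'=c\,\sigma$ for some constant $c$.}
\end{enumerate}

In (H2), an inadmissible initial configuration is replaced by the empty one. The
probability of this tends to zero.

\begin{remark}
\label{rem:face}
Every $\Pi_f$ is ergodic under translations. By uniqueness of the ergodic
decomposition, a random translation invariant probability measure whose mean lies
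in $\cG$ lies in $\cG$ almost surely.
\end{remark}

\section{Hard balls}
\label{sec:balls}

\subsection{Definitions and the main result}

Fix $a\in(0,1/2)$. Consider $N$ balls of diameter $a$ and unit mass in
$(\R/L\Z)\times\T^{d-1}$, which fly freely and collide elastically. The flow is
defined for all times almost everywhere, and it preserves the Lebesgue measure
\cite{A75}. Put $\eps=N/L$, and multiply both the time and the first coordinate
by $\eps$. This is only a change of units. It brings us to the setting of Section
\ref{sec:setup}, with the admissibility condition
$$
\eps^{-2}|x_i-x_j|^2+|y_i-y_j|^2\ge a^2\quad\text{for } i\ne j .
$$
In the new units the mean free time is of order one. The volume fraction is a
constant multiple of $\eps$.

\begin{theorem}
\label{thm:hyp}
For hard balls, (H1)--(H3) hold. Consequently, (LE) holds.
\end{theorem}

Let $\operatorname{dist}$ be a metric for the weak convergence of probability
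measures on $\Omega$. The next theorem spells out the uniformity in (LE).

\begin{theorem}
\label{thm:main}
For every $K>0$ and $\eta\in(0,1)$ there is $\delta>0$ such that, whenever
$\eps<\delta$ and $N,T>1/\delta$, the set $B$ of admissible initial conditions
with $\operatorname{dist}(\cL_T,\cG)>\eta$ satisfies:
\begin{enumerate}
\item[(a)] $P(B)\le\eta$ for every initial law with $H(P)\le KN$;
\item[(b)] $\lambda_N(B)\le e^{-KN}$.
\end{enumerate}
The same holds if $[0,T]$ is replaced by any time interval of length $T$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Theorem \ref{thm:hyp}]
A sequence of counterexamples to (a) with $\delta\to0$ would contradict (LE). If
(b) failed, then $P=\lambda_N(\cdot\,|B)$ would have $H(P)\le KN$ and $P(B)=1$,
contradicting (a). The last statement follows from the conservation of $H(P)$.
\end{proof}

The canonical Gibbs measure is $\lambda_N$ conditioned on admissibility, an event
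of probability at least $(1-\eps)^N$. Since $K$ is arbitrary, (b) also holds for
the Gibbs measure. The time average cannot be dropped. Indeed, by running the
flow backward, we can make the gas have any law of entropy at most $KN$ at any
prescribed time.

\subsection{Euler equations}

Let $\psi(v)=(1,v,|v|^2/2)$. Let $\bar f(s,X,v)$, with $0\le s\le s_0$ and
$X\in\T$, be a smooth family of Maxwellians with positive density and total mass
one, such that
\begin{equation}
\label{eq:euler}
\partial_s\int\psi\bar f\,dv+\partial_X\int u\,\psi\bar f\,dv=0 .
\end{equation}
These are the compressible Euler equations of the monatomic ideal gas, for flows
that depend on one space variable. We start the $N$ balls independently with law
$N^{-1}\bar f(0,x/N,v)\,dx\,dy\,dv$, and condition on admissibility.

\begin{theorem}
\label{thm:euler}
Let $\eps\to0$ and $N\to\infty$ along arbitrary sequences. Assume that for some
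$\kappa>0$
\begin{align}
\frac1{N^2}\,\E\int_0^{Ns_0}\sum_ie^{\kappa|v_i(t)|}\,dt&=O(1),
\label{eq:tail}\\
\frac1{N^2}\,\E\sum_{\text{collisions in }[0,Ns_0]}(1+|v|^2+|v_*|^2)&=o(1/\eps),
\label{eq:coll}
\end{align}
where $v,v_*$ are the velocities of the colliding balls. Then for all continuous
$\varphi$ and all bounded continuous $g:\Omega\to\R$,
$$
\iint\varphi(s,X)\,\E\,g(\tau_{NX}\omega_{Ns})\,dX\,ds\ \longrightarrow\
\iint\varphi(s,X)\,\Pi_{\bar f(s,X,\cdot)}(g)\,dX\,ds .
$$
\end{theorem}

In equilibrium, the left hand sides of \eqref{eq:tail} and \eqref{eq:coll} are
both of order one. Neither assumption concerns ergodicity or independence. The
first controls the cubic term in the energy current. This term is avoided in
\cite{OVY93} by modifying the kinetic energy, and in \cite{NY03} by an assumption
similar to \eqref{eq:tail}. The second makes the transport across the diameters
of colliding balls negligible.

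\section{Proof of Theorem \ref{thm:abs}}
\label{sec:abs}

Fix sequences as in (LE), with $H(P_n)\le KN_n$. Constants $C$ depend only on $K$
and $d$. Let $\tilde\mu_n=\E\,\cL_{T_n}$. This is the law of the configuration
seen from a point chosen uniformly in $(\R/N_n\Z)\times[0,T_n]$. By Remark
\ref{rem:face}, it is enough to show that $\tilde\mu_n$ is tight and that its
limit points belong to $\cG$. We will often use the entropy inequality
$$
\E_PF\le H(P|P')+\log\E_{P'}e^F .
$$

\subsection{The limit process}

The entropy inequality with $F=\sum|v_i|^2/4$ gives
\begin{equation}
\label{eq:mom}
\E_{\tilde\mu_n}\sum_{x_i\in[0,1]}(1+|v_i|^2)\le C .
\end{equation}
The Poisson process $\Pi_M$ on $\R/N\Z$ has exactly $N$ points with probability
at least $1/(3\sqrt N)$. So at each time, the law of the gas has entropy at most
$H(P_n)+\log(3\sqrt{N_n})$ relative to it. Relative entropy is convex, and it is
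superadditive over disjoint intervals because the reference measure is a product.
Hence the restrictions to $[-\ell,\ell]$ satisfy
\begin{equation}
\label{eq:ent}
H_{[-\ell,\ell]}(\tilde\mu_n|\Pi_M)\le C\ell,\qquad 1\le\ell\le N_n/4 .
\end{equation}

Now look at the whole trajectory from the same random point. Record it at all
rational times, positive and negative, and forget the transversal coordinates.
By \eqref{eq:mom}, the resulting laws are tight in the product topology, and so
are the $\tilde\mu_n$. Pass to a subsequence along which they converge to $Q$ and
$\tilde\mu$ respectively. Since $T_n\to\infty$, the law $Q$ is invariant under
translations and rational time shifts. Its one-time marginal $\mu$ is the
projection of $\tilde\mu$. By lower semicontinuity, $\mu$ satisfies
\eqref{eq:mom}, and \eqref{eq:ent} for all $\ell\ge1$.

\begin{lemma}
\label{lem:couple}
Let $A,T\ge1$ and let $\ell$ be large enough depending on $A$ and $T$. There is a
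law $Q^\ell$ on trajectories with $H(Q^\ell|R^\ell)\le C\ell$, which can be
coupled with $Q$ so that the two trajectories agree in the window $|x|<\ell/2$,
$0\le t\le T$, with probability at least $1-C/A$.
\end{lemma}

\begin{proof}
By the Hardy--Littlewood maximal inequality on the circle and \eqref{eq:mom},
condition \eqref{eq:good} holds with $\tilde\mu_n$-probability at least $1-C/A$.
Let $Q_n^\ell$ and $R_n^\ell$ be the laws of the isolated evolution of the
particles in $[-\ell,\ell]$, started from $\tilde\mu_n$ and $\Pi_M$ respectively.
They are images under the same map, so $H(Q^\ell_n|R^\ell_n)\le C\ell$ by
\eqref{eq:ent}. By (H2), $R_n^\ell\to R^\ell$. Take a subsequential limit of the
joint law of the true and the isolated evolution. The entropy bound survives,
because relative entropy is jointly lower semicontinuous. Agreement in the open
window is a closed condition, so (H1) gives the last claim.
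\end{proof}

Letting $A\to\infty$, we see that $Q$-almost surely the trajectory coincides in
every bounded window with a trajectory of the random collision process. It
therefore extends uniquely to a right continuous trajectory, defined for all real
times, with straight motion between crossings. The crossings are locally finite
and occur at distinct times. By right continuity, $Q$ is invariant under all time
shifts. Unless another law is indicated, $\E$ refers to $Q$ for the rest of this
section.

\subsection{Statistics of crossings}

To a crossing we attach the marks $(\zeta,\alpha,\alpha')$. Here
$\zeta=(\xi,V,b)$, where $\xi$ is the configuration of all other particles seen
from the crossing, and $V,b,\alpha,\alpha'$ are as in \eqref{eq:pair}. Thus
$(\zeta,\alpha)$ is the configuration just before the crossing, and
$(\zeta,\alpha')$ is the one just after. By stationarity, there is a measure $m$
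such that for all $F\ge0$,
\begin{equation}
\label{eq:palm}
\E\sum_{\text{crossings}}F(x,t,\zeta,\alpha,\alpha')=\int F\,dx\,dt\,dm .
\end{equation}
Let $m^-$ and $m^+$ be its images under $(\zeta,\alpha)$ and $(\zeta,\alpha')$.

We do not know that $m$ is finite, so we need a cutoff. Fix a bounded open
interval $\Lambda$. An \emph{event} is a crossing inside $\Lambda$, or a
\emph{passage} of a particle through $\partial\Lambda$. By stationarity, the
expected number of passages per unit time is
$2\,\E_\mu\sum_{x_i\in[0,1]}|u_i|$, which is finite.

Extend the particles of $\omega$ that lie in $\Lambda$ to straight lines in the
$(x,t)$ plane. Put $\chi_k(\omega)=1$ if any two distinct times at which two of
these lines meet differ by at least $1/k$, and $\chi_k(\omega)=0$ otherwise. Then
$\chi_k\uparrow1$ as $k\to\infty$, and $\chi_k(\omega_t)$ is constant between
events. If $\chi_k=1$ just before a crossing in $\Lambda$, then the previous
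event either was a passage or took place at least $1/k$ earlier. If $\chi_k=1$
just after a crossing, the corresponding statement holds for the next event.
Therefore, for every $t_0$,
\begin{equation}
\label{eq:finite}
\E\sum_{\text{crossings in }\Lambda\times[0,t_0]}
\big(\chi_k(\omega_{t-})+\chi_k(\omega_t)\big)<\infty .
\end{equation}
Call a function of the marks \emph{local} if it depends on $\xi$ only through a
bounded interval. By \eqref{eq:palm} and \eqref{eq:finite}, for each of $m^\pm$
there are integrable local functions increasing to $1$. In particular, $m$ and
$m^\pm$ are $\sigma$-finite.

\begin{lemma}
\label{lem:iso}
There is a measure $\bar m$ such that $m^-=m^+=\bar m(d\zeta)\,\sigma(d\alpha)$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}
\label{eq:forward}
m=m^-(d\zeta,d\alpha)\,\cK(\alpha,d\alpha') .
\end{equation}
Let $F(\zeta,\alpha,\alpha')\in[0,1]$ be local and measurable, and let $\cK F$ be
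its average in $\alpha'$ with respect to $\cK(\alpha,\cdot)$. Fix $J$. For a unit
square $\square$ of the $(x,t)$ plane, let $S_\square$ be the sum of $F-\cK F$
over the first $J$ crossings in $\square$. Take integers $T$ and $\ell/4$, and
let $S$ be the sum of $S_\square$ over the $\ell T/4$ squares that tile
$[0,\ell/4)\times[0,T)$.

Under $R^\ell$, the variable $S$ is a sum of at most $J\ell T/4$ martingale
differences, each ranging over an interval of length one. Hence
$\log\E_{R^\ell}e^{\pm\beta S}\le\beta^2J\ell T/32$ for $\beta>0$. We apply the
entropy inequality to $Q^\ell$, and then use the coupling of Lemma
\ref{lem:couple} and the stationarity of $Q$. For large $\ell$ this gives
$$
|\E S_\square|\le\frac{C}{\beta T}+\frac{\beta J}{8}+\frac{CJ}{A}.
$$
The left hand side does not depend on $A$, $T$ or $\beta$, so it is zero. Letting
$J\to\infty$, we get $m(F)=m^-(\cK F)$ by monotone convergence. Since there are
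$m^-$-integrable local functions increasing to $1$, this implies
\eqref{eq:forward}.

The time reversed trajectories are trajectories of the same flow, with the same
entropy bound. Reversal exchanges $\alpha$ and $\alpha'$, and changes the signs
of the velocities in $\zeta$. So \eqref{eq:forward} for the reversed sequence
reads
$$
m=m^+(d\zeta,d\alpha')\,\cK(\alpha',d\alpha) .
$$
Disintegrate both expressions for $m$ with respect to a finite measure equivalent
to the $\zeta$-marginal of $m$. Then (H3) applies for almost every $\zeta$, and
the lemma follows.
\end{proof}

\subsection{Invariance under the free flow}

Let $\Phi_t$ be the free flow $(x,v)\mapsto(x+ut,v)$, acting on configurations.
It is well defined $\mu$-almost everywhere by \eqref{eq:mom}.

\begin{lemma}
\label{lem:free}
The measure $\mu$ is invariant under $\Phi_t$.
\end{lemma}

\begin{proof}
Let $g$ be bounded and depend only on the particles with $|x|,|v|\le r$. Fix
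$t_0>0$, and let $\Lambda$ contain $[-r(1+t_0),r(1+t_0)]$. For $0\le t\le t_0$,
put
$$
Z_t=g(\Phi_{t_0-t}\omega_t)\,\chi_k(\omega_t).
$$
The first factor depends only on the particles in $\Lambda$. Both factors are
constant between events. By \eqref{eq:palm}, \eqref{eq:finite} and $m^-=m^+$, the
sum of the jumps of $Z$ at crossings has mean zero. At a passage only $\chi_k$
can jump. The number of passages is integrable, so their expected contribution
tends to zero as $k\to\infty$, by dominated convergence. Thus
$\E Z_{t_0}-\E Z_0\to0$, which means that $\mu(g)=\mu(g\circ\Phi_{t_0})$.
\end{proof}

The next lemma is due to Eyink and Spohn \cite{ES94}, who built on work of
Kallenberg \cite{K78}. We include a proof of the version we need.

\begin{lemma}
\label{lem:cox}
We have $\mu=\int\Pi_f\,\pi(df)$ for a probability measure $\pi$ on nonnegative
functions $f$ with $\int(1+|v|^2)f\,dv<\infty$.
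\end{lemma}

\begin{proof}
Color the particles red or black by independent fair coins. Let $\omega^b$ be the
black configuration and $\mu^b$ its law. Define a finite measure by
$$
\Gamma(D)=\E\sum_{(x,v)\text{ red},\ x\in[0,1]}1_D(\tau_x\omega^b,v).
$$
Under the colored $\Pi_M$, the red particles form a Poisson process independent
of the black ones. By \eqref{eq:ent} and the chain rule, the conditional law of
the red particles in $[-\ell,\ell]$, given the black ones there, has mean entropy
at most $C\ell$ relative to this Poisson process. Let $D$ depend on the
configuration only through a bounded interval. Apply the entropy inequality to
$\beta$ times the number of red particles, away from the ends of
$[-\ell,\ell]$, with $(\tau_x\omega^b,v)\in D$. Dividing by $2\ell$ and letting
$\ell\to\infty$, we obtain
$$
\beta\,\Gamma(D)\le C+e^\beta\,(\mu^b\otimes M\,dv)(D),\qquad\beta>0 .
$$
By approximation this holds for all measurable $D$. So $\Gamma$ has a density
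$p(\omega,v)$ with respect to $\mu^b\otimes dv$.

By Lemma \ref{lem:free} and translation invariance, both measures are preserved
by the maps $(\omega,v)\mapsto(\tau_{ut}\Phi_t\omega,v)$. Thus, for almost every
$v$, the function $\arctan p(\cdot,v)$ is invariant under the subgroup $\R(u,1)$
of the $\R^2$-action $\tau_x\Phi_t$ on $L^2(\mu^b)$. Its spectral measure is then
carried by the line orthogonal to $(u,1)$. These lines are disjoint away from the
origin, so only countably many of them carry any spectrum outside the origin
(this argument is from \cite{PS71}). Hence $p(\cdot,v)$ is translation invariant
for almost every $v$. Translation invariant events agree almost surely with tail
events, so we may take $p(\omega,\cdot)$ to be unchanged when one point is removed
from $\omega$.

A given particle is equally likely to be red or black, independently of the
others. Therefore, for $F\ge0$,
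$$
\E\sum_{z\in\omega^b}F(z,\omega^b\setminus z)
=\E\sum_{z\text{ red}}F(z,\omega^b)
=\E\int F\big((x,v),\omega^b\big)\,p(\omega^b,v)\,dx\,dv .
$$
We may multiply $F$ by any function of $p(\omega^b,\cdot)$. By Mecke's
characterization \cite[Theorem 4.1]{LP17}, conditionally on $p(\omega^b,\cdot)$
the process $\omega^b$ is Poisson with this intensity.

Finally, the law of a point process is determined by that of its thinning.
Indeed, if $0\le g\le1$ has bounded support in $x$, then $\E\prod(1-\beta g(z))$
is analytic in the disk $|\beta-1|<1$, and $\mu^b$ determines it for
$0<\beta\le1/2$. So $\mu$ is the mixture of the $\Pi_f$ with $f=2p$. The moment
bound follows from \eqref{eq:mom}.
\end{proof}

\subsection{The intensity is Maxwellian}

By Mecke's formula, the analogue of $m^-$ for the free flow started from $\mu$ is
\begin{equation}
\label{eq:m0}
m^0=\int\pi(df)\,\Pi_f(d\xi)\,f(v)f(v_*)\,2^{-d}b^{d}\,dV\,db\,\sigma(d\alpha),
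\end{equation}
with $v,v_*$ as in \eqref{eq:pair}.

\begin{lemma}
\label{lem:trace}
We have $m^-=m^0$.
\end{lemma}

\begin{proof}
Let $F(\zeta,\alpha)\in[0,1]$ vanish unless $|v|,|v_*|\le r$, and depend on $\xi$
only through its particles with $|x|,|v|\le r$. Given a configuration $\omega$ at
time $t\in[0,1]$, extend its particles to straight lines. Call a line
\emph{visible} if its speed is at most $r$ and it meets $[-r,r+1]\times[0,1]$.
Let $I_J(t,\omega)$ be the indicator that there are at most $J$ visible lines.
Let $G(t,\omega)$ be the sum of $F$ over the crossings of the straight lines in
$[0,1]\times(t,1]$. Choose $\Lambda$ so large that visible lines stay in it
during $[0,1]$, and put
$$
\Psi(t,\omega)=G(t,\omega)\,I_J(t,\omega)\,\chi_k(\omega),\qquad
Z_t=\Psi(t,\omega_t).
$$
Then $0\le Z_t\le J^2$, $Z_1=0$, and $Z$ is constant between events. Its jump at a
crossing $(x,t)$ equals
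$$
\big[\Psi(t,\omega_t)-\Psi(t,\omega_{t-})\big]
-1_{[0,1]}(x)\,F(\zeta,\alpha)\,I_J(t,\omega_{t-})\,\chi_k(\omega_{t-}).
$$
As in Lemma \ref{lem:free}, the brackets sum to zero in the mean, and the
passages contribute nothing as $k\to\infty$. Letting then $J\to\infty$, we get
$m^-(F)=\E\,G(0,\omega_0)=m^0(F)$.

Consider the set where $|v|,|v_*|\le r$ and $\xi$ has at most $J$ particles with
$|x|,|v|\le r$. It has finite $m^0$-measure by \eqref{eq:m0}, since
$\rho^je^{-2r\rho}$ is bounded in $\rho\ge0$ for each $j$. These sets cover the
space, so the functions $F$ determine the measure.
\end{proof}

By the ergodic theorem, $\xi$ determines $f$ in \eqref{eq:m0}. So Lemmas
\ref{lem:iso} and \ref{lem:trace} show that, for $\pi$-almost every $f$, the
product $f(v)f(v_*)$ agrees almost everywhere with a function of $v+v_*$ and
$|v-v_*|$.

It is classical that such an $f$ is Maxwellian. We recall Perthame's argument
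(see \cite{V02}). If $f\neq0$, let $\phi$ be the characteristic function of
$f/\int f$. It is $C^2$, and $\phi(k+l)\phi(k-l)$ depends only on $k$ and $|l|$.
Expanding in $l$, we find that the Hessian of $\log\phi$ is a scalar matrix
$c(k)\,\mathrm{Id}$ wherever $\phi\ne0$. For $i\ne j$ we have
$\partial_jc=\partial_i(\partial_i\partial_j\log\phi)=0$ in the sense of
distributions. So $\phi$ is an isotropic Gaussian on the component of
$\{\phi\ne0\}$ containing the origin, and by continuity this component is $\R^d$.
The variance is positive because $f$ is a density.

\subsection{The transversal coordinates}

Fix $s>0$. A time shift by $\eps_ns$ changes $\tilde\mu_n$ by $o(1)$ in total
variation. Under $\mu$, the particles in a bounded interval are finite in number
and have distinct positions. Together with (H1), this shows that with probability
tending to one, the particles in a given bounded interval move freely for the
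time $\eps_ns$. Hence $\tilde\mu$ is invariant under the map
$y_i\mapsto y_i+sv_i^\perp$, applied to all particles. By Lemma \ref{lem:cox}, the
components of the vectors $v_i^\perp$ are almost surely rationally independent.
By Weyl's theorem, given the points $(x_i,v_i)$, the $y_i$ are independent and
uniform. Thus $\tilde\mu\in\cG$, and Theorem \ref{thm:abs} is proved.

\section{Background on dispersing billiards}
\label{sec:back}

Consider two balls in $\R\times\T^{d-1}$, in the original units. Their center of
mass moves freely. Their relative position performs a billiard motion outside the
ball of radius $a$ around the origin. It may hit this ball several times, because
of the periodicity.

An incoming line is described by its direction $\alpha\in S^{d-1}$, with
$\alpha_1\ne0$, and its \emph{phase} $\theta\in\T^{d-1}$, the point where it meets
$\{0\}\times\T^{d-1}$. We call $(\alpha,\theta)$ a \emph{miss} if the line avoids
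the closed ball. We call it a \emph{hit} if the trajectory touches the ball a
positive finite number of times, never tangentially, and leaves along a line
$(\alpha',\theta')$ with $\alpha_1'\ne0$ and $\alpha'\ne\alpha$. For a miss we put
$(\alpha',\theta')=(\alpha,\theta)$. Hits and misses are called \emph{regular}. We
use three standard facts, see \cite{SC87,CM06}.

\begin{enumerate}
\item[(B1)] At a hit, the map $\theta\mapsto\alpha'$ is a local diffeomorphism.
Indeed, a parallel beam becomes strictly divergent at the first reflection and
stays so.
\item[(B2)] Hits and misses form open sets, on which the outgoing motion depends
smoothly on $(\alpha,\theta)$. Their union has full measure. Indeed, tangencies
form a null set, almost every trajectory that enters the slab
$[-a,a]\times\T^{d-1}$ leaves it because the Liouville measure is preserved, and
(B1) takes care of the condition $\alpha'\ne\alpha$.
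\item[(B3)] The scattering map $(\alpha,\theta)\mapsto(\alpha',\theta')$ preserves
$|\alpha_1|\,d\alpha\,d\theta$. It commutes with
$(\alpha,\theta)\mapsto(-\alpha,-\theta)$, and it sends $(-\alpha',\theta')$ to
$(-\alpha,\theta)$.
\end{enumerate}

For $\alpha\in\bH$, let $\cK(\alpha,\cdot)$ be the law of the element of
$\{\alpha',-\alpha'\}\cap\bH$ when $\theta$ is uniform. By (B2) this is defined
for almost every $\alpha$. For the remaining $\alpha$, let $\cK(\alpha,\cdot)$ be
proportional to $\sigma$. By (B3), the measure
$\sigma(d\alpha)\cK(\alpha,d\alpha')$ is symmetric.

\section{Proof of Theorem \ref{thm:hyp}}
\label{sec:ver}

\subsection{Proof of (H1)}

We use an energy argument in the spirit of \cite{DF77}. Let $\ell_0=32AT^2$ and
$\eps_0=1/(4A)$. Let $s(r)$ be the largest speed that occurs in $|x|\le r$ during
$[0,T]$. We claim that
\begin{equation}
\label{eq:speed}
s(r)\le\sqrt{2Ar}\qquad\text{for }r=2^j\ell,\quad j\ge0 .
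\end{equation}
For $r\ge N/2$, this follows from \eqref{eq:good} and the conservation of energy.
Suppose it holds for $2r$. Mark the balls that start outside $[-2r,2r]$, and mark
any other ball when it collides with a marked one. Inside $[-2r,2r]$, the distance
from the origin to the nearest marked ball can decrease in two ways. It decreases
continuously at rate at most $s(2r)$, and it jumps by at most $\eps a$ when a new
ball is marked. There are at most $2Ar$ such jumps. The total decrease is at most
$$
2T\sqrt{Ar}+2\eps aAr<r .
$$
So no marked ball enters $[-r,r]$. The sum of $|v_i|^2$ over unmarked balls never
increases, and initially it is at most $2Ar$. This proves \eqref{eq:speed} by
downward induction.

Now run the true evolution together with the isolated evolution of the balls that
start in $[-\ell,\ell]$. Mark all other balls, and mark a ball when it collides
with a marked one in either evolution. Until it is marked, a ball has the same
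trajectory in both. In both evolutions, the speeds in $[-\ell,\ell]$ are at most
$\sqrt{2A\ell}$. As before, the marked balls advance by at most
$T\sqrt{2A\ell}+\eps aA\ell<\ell/2$. This proves (H1).

\subsection{Proof of (H2)}

We condition on the number $n$ of balls, and fix a time horizon $T$. Lift the
transversal coordinate to $Y\in\R^{d-1}$, with $y=Y/\eps \bmod 1$. Then
$q=(x,Y)$ satisfies $\dot q=v$. If $Y$ is uniform on the unit cube, then $y$ is
uniform up to an error $O(\eps)$ in total variation. So it is enough to prove the
convergence when the initial condition $z=(q_i,v_i)_{i\le n}\in\R^{2dn}$ has a
fixed probability density.

\medskip
{\bf Step 1: the limit trajectories.}
Given $z$ and phases $\theta_1,\theta_2,\dots$, define a trajectory as follows.
The points $q_i$ move along straight lines. At the $c$-th crossing, that is, the
$c$-th time $t_c$ at which $x_i=x_j$ for some $i<j$, the direction of $v_i-v_j$ is
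changed by the scattering map with phase $\theta_c$. The quantities $v_i+v_j$ and
$|v_i-v_j|$ are kept. For independent uniform phases, the points $(x_i,v_i)$ form
the random collision process.

Let $\cU_k$ be the set of $(z,\theta_1,\dots,\theta_k)$ for which there are
exactly $k$ crossings in $[0,T]$, all regular, and at distinct times in $(0,T)$.
This set is open. We claim that
\begin{equation}
\label{eq:full}
\text{for almost every } z\text{ and }(\theta_c)_{c\ge1},\quad
(z,\theta_1,\dots,\theta_k)\in\cU_k\ \text{ for some }k .
\end{equation}
Consider the flux measure
$\gamma=\sum_{i<j}|u_i-u_j|\,\delta(x_i-x_j)\,dz\,dt$ on crossing states with
$t>0$. Let $\gamma_1$ be the image of the Lebesgue measure at time zero under the
flight to the first crossing. Let $\cP$ be the kernel that takes one crossing to
the next. Scattering with a uniform phase preserves $\gamma$, by (B3). Free flight
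is injective and preserves flux. Hence $\gamma_1+\gamma\cP\le\gamma$, and by
iteration $\sum_{k\ge0}\gamma_1\cP^k\le\gamma$. By conservation of energy,
trajectories that start in a bounded set stay in a bounded set up to time $T$, and
$\gamma$ is finite there. So the number of crossings is almost surely finite. The
same bound shows that irregular crossings, simultaneous crossings, and crossings
at a prescribed time almost surely do not occur. This proves \eqref{eq:full} and
the first part of (H2).

\medskip
{\bf Step 2: equations for the true phases.}
Suppose that the lines of two true balls $i,j$ satisfy $x_i=x_j$ at time $t$, with
$Y_i-Y_j=h$, and that no other ball is near. The phase of their encounter is
$\theta=h/\eps \bmod 1$. If it is regular, the encounter lasts for a time
$O(\eps)$. The outgoing lines are those of Step 1, shifted by
$\pm\eps\,S(\alpha,\theta)$, where $S$ is smooth and vanishes for a miss.

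Work near a point of $\cU_k$, where the sequence of crossing pairs is fixed, and
so is the set of hits. Apply the rule just described $k$ times, shifts included,
but treat $\theta_1,\dots,\theta_k$ as free parameters. Let $h_c^\eps(z,\theta)$
be the value of $Y_i-Y_j$ on the incoming lines at the $c$-th crossing. This is a
smooth function of $(\eps,z,\theta)$, up to and including $\eps=0$. It depends
only on $z$ and on the phases of the hits before $c$.

Suppose that $(z,\theta)$ lies in a given compact subset of $\cU_k$, that $\eps$
is small, and that
\begin{equation}
\label{eq:phases}
\theta_c=h_c^\eps(z,\theta)/\eps \bmod 1,\qquad c=1,\dots,k .
\end{equation}
Then the encounters are separated from each other. By induction on $c$, the
constructed lines are the true trajectory, except during the encounters. In
particular, \eqref{eq:phases} has at most one such solution
$\theta=\theta^\eps(z)$. We will prove that for $F\in C_c^\infty(\cU_k)$,
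\begin{equation}
\label{eq:equi}
\lim_{\eps\to0}\int F(z,\theta^\eps(z))\,dz=\iint F(z,\theta)\,dz\,d\theta ,
\end{equation}
where the integrand on the left is zero if there is no solution.

This implies (H2). Indeed, by approximation in $L^1$ we may insert any probability
density in $z$ on both sides. By \eqref{eq:full}, the limit measures on the sets
$\cU_k$ then have total mass one. So the law of $(k,z,\theta^\eps)$ converges
weakly, and the finite dimensional distributions converge with it.

\medskip
{\bf Step 3: nondegeneracy.}
We split $\theta=(\theta_{\rm hit},\theta_{\rm miss})$ and
$h=(h_{\rm hit},h_{\rm miss})$. By (B1), we may use the outgoing directions
$\alpha_c'$ of the hits as local coordinates in place of $\theta_{\rm hit}$.

\begin{lemma}
\label{lem:sub}
The map $(z,\theta_{\rm hit})\mapsto h^0_{\rm hit}$ is a submersion.
\end{lemma}

\begin{proof}
We construct a smooth local right inverse through a given point. Fix the positions
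of all particles at times $0$ and $T$. Given $h_{\rm hit}$ and points
$(t_c,Q_c)\in\R\times\R^d$, one for each hit, place the two particles of the hit
$c$ at $Q_c\pm(0,h_c/2)$ at time $t_c$. Join the consecutive positions of each
particle by segments $e$, with displacement $\Delta q_e$ and duration
$\Delta t_e$. The action is
$$
\sum_e\frac{|\Delta q_e|^2}{2\Delta t_e}.
$$
It is stationary in $Q_c$ and in $t_c$ exactly when momentum and energy are
conserved at $c$. Thus the given trajectory is a critical point, and nearby
critical points are trajectories of Step 1 with the prescribed $h_{\rm hit}$.

With $v_e=\Delta q_e/\Delta t_e$, the second variation in the variables
$(t_c,Q_c)$ is
$$
\sum_e\frac{|\delta\Delta q_e-v_e\,\delta\Delta t_e|^2}{\Delta t_e}.
$$
Suppose it vanishes on a nonzero variation, and let $c$ be the earliest hit that
is moved. Its two incoming segments start at points that are not moved. Hence
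$\delta Q_c=v_i\,\delta t_c=v_j\,\delta t_c$. Since $v_i\ne v_j$, the hit $c$ is
not moved, which is a contradiction. So the critical point is nondegenerate. By
the implicit function theorem, it persists and depends smoothly on $h_{\rm hit}$.
\end{proof}

Misses create no new parameters, so the full map $h^0$ need not be a submersion.
The following weaker property is enough.

\begin{lemma}
\label{lem:res}
If $m=(m_1,\dots,m_k)\in(\Z^{d-1})^k$ is nonzero, then the gradient of
$m\cdot h^0$ in $(z,\theta_{\rm hit})$ is nonzero almost everywhere.
\end{lemma}

\begin{proof}
At a hit, the relative velocity changes by the reflection
$w\mapsto w-2(w\cdot\nu)\nu$, where $\nu=(\alpha-\alpha')/|\alpha-\alpha'|$. We use
these unit vectors, one for each hit, as local coordinates in place of
$\theta_{\rm hit}$. Let $c$ be the first index with $m_c\ne0$, and let $i,j$ be the
particles of this crossing. In place of $z$, we use the $n$ lines just after the
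crossing $c$, written as $t\mapsto(x_p,Y_p)+tv_p$. This is a smooth change of
coordinates, because the construction can be run backward. We then have
\begin{equation}
\label{eq:pole}
h_c^0=Y_i-Y_j-\frac{x_i-x_j}{u_i-u_j}\,(v_i^\perp-v_j^\perp).
\end{equation}

For $l>c$, let $D_l$ be the relative longitudinal velocity just before the
crossing $l$. It is a polynomial in the velocities and the vectors $\nu$. Each
later $h^0_l$ is a polynomial in our coordinates and in the reciprocals of
$D_{c+1},\dots,D_l$. These formulas make sense on the whole product of $\R^{2dn}$
and the spheres, wherever the denominators are nonzero. This product is a
connected analytic manifold. If the lemma fails, then after clearing denominators
we see that the gradient of $m\cdot h^0$ vanishes wherever it is defined.

We claim that no $D_l$ with $l>c$ vanishes identically on
$\Sigma=\{u_i=u_j\}$. Let $p,p'$ be the particles of the crossing $l$. Suppose
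first that neither has a hit strictly between $c$ and $l$. Two lines cross only
once, so $\{p,p'\}\ne\{i,j\}$, and $D_l=u_p-u_{p'}$ is not identically zero on
$\Sigma$. Otherwise, take the last hit before $l$ that involves $p$ or $p'$. For
the same reason it involves only one of them. Let $w$ be its incoming relative
velocity and $\nu$ its unit vector. Then $D_l$ equals $\pm(w\cdot\nu)\nu_1$ plus
terms that do not depend on $\nu$. So $D_l$ is not constant in $\nu$, unless $w=0$.
For fixed earlier unit vectors, the velocities at this hit are an orthogonal
transformation of $(v_1,\dots,v_n)$. Hence $w=0$ only on a subspace of codimension
$d\ge2$, which cannot contain the hyperplane $u_i=u_j$. The claim follows.

Since $\Sigma$ is connected and analytic, it has a point where all the $D_l$,
$l>c$, are nonzero and $(x_i-x_j)\,m_c\cdot(v_i^\perp-v_j^\perp)\ne0$. Near this
point, $m_c\cdot h^0_c$ has a pole by \eqref{eq:pole}, and all other terms of
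$m\cdot h^0$ are smooth. So the gradient does not vanish identically.
\end{proof}

{\bf Step 4: proof of \eqref{eq:equi}.}
By a partition of unity and uniform approximation, we may assume that
$F=F_1(z,\theta_{\rm hit})F_2(\theta_{\rm miss})$, with smooth factors supported in
small balls whose product lies in $\cU_k$. Write $\mathbf e(t)=e^{2\pi it}$, and
expand $F_2$ in its absolutely convergent Fourier series. It is then enough to
find, for each fixed $m_{\rm miss}$, the limit of
$$
I^\eps=\int F_1(z,\theta_{\rm hit})\,
\mathbf e\big(m_{\rm miss}\cdot h^\eps_{\rm miss}/\eps\big)\,dz ,
$$
where $\theta_{\rm hit}$ solves those equations in \eqref{eq:phases} that belong to
hits. Note that $|I^\eps|$ is bounded uniformly in $\eps$ and $m_{\rm miss}$.

The map $(z,\theta_{\rm hit})\mapsto(z,h^\eps_{\rm hit}/\eps-\theta_{\rm hit})$ is
triangular, with Jacobian $\pm1$. Push the measure
$F_1\,\mathbf e(m_{\rm miss}\cdot h^\eps_{\rm miss}/\eps)\,dz\,d\theta_{\rm hit}$
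forward by the second component of this map. The result has a smooth density on
the torus, and $I^\eps$ is the value of this density at zero. Summing its Fourier
series, we get
$$
I^\eps=\sum_{m_{\rm hit}}\iint F_1\,
\mathbf e\Big(\frac{m\cdot h^\eps-\eps\,m_{\rm hit}\cdot\theta_{\rm hit}}{\eps}\Big)
\,dz\,d\theta_{\rm hit},\qquad m=(m_{\rm hit},m_{\rm miss}).
$$

If $|m_{\rm hit}|$ is large and $\eps$ is small, then by Lemma \ref{lem:sub} the
gradient of the numerator is at least a constant times $|m_{\rm hit}|$ on the
support of $F_1$. All its derivatives are $O(|m_{\rm hit}|)$. Repeated integration
by parts bounds the term by $C_p(\eps/|m_{\rm hit}|)^p$ for every $p$. So the sum
of these terms tends to zero.

Finitely many terms remain. If $m\ne0$, then by Lemma \ref{lem:res} the critical
points of $m\cdot h^0$ form a closed null set. We cut out a neighborhood of small
measure and integrate by parts on the rest. This shows that the term tends to
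zero. Therefore $I^\eps\to\iint F_1$ if $m_{\rm miss}=0$, and $I^\eps\to0$
otherwise. This proves \eqref{eq:equi} and (H2).

\subsection{Proof of (H3)}

By (B1), $\cK(\alpha,\cdot)$ is the sum of an atom $p(\alpha)\delta_\alpha$, where
$p(\alpha)<1$, and an absolutely continuous measure. Restrict the identity in (H3)
to $\alpha\ne\alpha'$ and take marginals. We find that $(1-p)m$ and $(1-p)m'$ are
absolutely continuous. So $m=g\sigma$ and $m'=g'\sigma$ with finite densities.
Since $\sigma(d\alpha)\cK(\alpha,d\alpha')$ is symmetric, we have
$g(\alpha)=g'(\alpha')$ almost everywhere with respect to this measure.

Fix $\alpha\in\bH$. The line with direction $\alpha$ through the point $(-a,0)$ is
reflected exactly once. Up to sign, it leaves in the direction
$\alpha^*=(\alpha_1,-\alpha^\perp)$. By (B1) and the implicit function theorem, the
absolutely continuous part of $\cK$ has a positive density on a product
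neighborhood of $(\alpha,\alpha^*)$. Hence $g$ near $\alpha$ and $g'$ near
$\alpha^*$ are almost everywhere equal to the same constant. Since $\bH$ is
connected, (H3) follows. This completes the proof of Theorem \ref{thm:hyp}.

\section{Proof of Theorem \ref{thm:euler}}
\label{sec:euler}

We use the relative entropy method \cite{Y91,OVY93}, in the form of a weak--strong
uniqueness argument for measure valued solutions, as in \cite{BDS11}. Large
velocities are treated as in \cite{NY03}. Constants may now depend on $\bar f$ and
on the bound in \eqref{eq:tail}.

The initial configuration is admissible with probability at least $(1-C\eps)^N$.
So the initial law $P$ has entropy $o(N)$ relative to the unconditioned product
law. By the entropy inequality, one-particle averages of functions with quadratic
growth in $v$ have the same limits under both laws. In particular, with
$\bar f_0=\bar f(0,\cdot,\cdot)$,
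$$
H(P)/N\to S_0:=\iint\bar f_0\log(\bar f_0/M)\,dv\,dX .
$$

Choose $(s,X)$ uniformly, and take a subsequential limit of the joint law of
$(s,X)$ and $\tau_{NX}\omega_{Ns}$. In the limit, the conditional law of the
configuration given $(s,X)$ is translation invariant. By (LE) with $T=Ns_0$, its
average lies in $\cG$. By Remark \ref{rem:face}, it equals
$\int\Pi_f\,\pi_{s,X}(df)$, where $\pi_{s,X}$ is carried by Maxwellians. We write
$\langle\cdot\rangle_s$ for integration with respect to $dv\,\pi_{s,X}(df)\,dX$.
We have to show that
$$
\cE(s)=\big\langle f\log(f/\bar f)-f+\bar f\big\rangle_s
$$
vanishes for almost every $s$.

\medskip
{\bf Step 1: entropy.}
Apply the argument for \eqref{eq:ent} to the average over any interval of values
of $s$. It shows that the limit has entropy at most $S_0$ per unit length,
relative to $\Pi_M$. The specific entropy of a translation invariant measure is
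the average of the specific entropies of its ergodic components
\cite[Theorem 15.20]{G11}. Hence, for almost every $s$,
\begin{equation}
\label{eq:second}
\big\langle f\log(f/M)-f+M\big\rangle_s\le S_0 .
\end{equation}

{\bf Step 2: conservation laws.}
Let $\phi(s,X)$ be smooth with values in $\R^{d+2}$. A collision changes
$N^{-1}\sum_i\phi(s,x_i/N)\cdot\psi(v_i)$ by at most
$C\eps N^{-2}(1+|v|^2+|v_*|^2)$. By \eqref{eq:coll}, the total contribution of the
collisions vanishes in the limit. The number of balls in a unit interval is
uniformly integrable by \eqref{eq:ent}, and large velocities are controlled by
\eqref{eq:tail}. So the terms that come from free flight converge. Thus, for
almost every $s$,
$$
\langle f\,\phi\cdot\psi\rangle_s=\iint\bar f_0\,\phi(0,X)\cdot\psi\,dv\,dX
+\int_0^s\big\langle f\,(\partial_s+u\partial_X)\phi\cdot\psi\big\rangle_{s'}\,ds' .
$$
We choose $\phi$ so that $\phi\cdot\psi=\log(\bar f/M)$, and subtract the result
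from \eqref{eq:second}. This gives
\begin{equation}
\label{eq:rel}
\cE(s)\le-\int_0^s\langle fD\rangle_{s'}\,ds',\qquad
D=(\partial_s+u\partial_X)\log\bar f .
\end{equation}

{\bf Step 3: Gronwall's inequality.}
Fix $(s,X)$ and put $e(f)=\int(f\log(f/\bar f)-f+\bar f)\,dv$. The function $D$ is a
cubic polynomial in $v$, and \eqref{eq:euler} says that $\int\psi D\bar f\,dv=0$.
The components of $\psi\bar f$ span the tangent space at $\bar f$ to the family of
Maxwellians. So $\int fD\,dv$ vanishes to second order at $\bar f$. Hence
$|\int fD\,dv|\le Ce(f)$ for Maxwellians whose parameters are near those of
$\bar f$.

For all other Maxwellians, $e(f)$ is bounded away from zero, and the entropy
inequality gives $\int(1+|v|^2)f\,dv\le Ce(f)$. In both cases, for every $r\ge1$,
$$
\Big|\int fD\,dv\Big|\le Cr\,e(f)+C\int_{|v|>r}|v|^3f\,dv .
$$
The bound \eqref{eq:tail} passes to the limit by Fatou's lemma. So
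\eqref{eq:rel} shows that $\cE$ is bounded, and that
$$
\cE(s)\le Cr\int_0^s\cE(s')\,ds'+Ce^{-\kappa r/2}.
$$
By Gronwall's inequality, $\cE(s)\le Ce^{Crs-\kappa r/2}$. Letting $r\to\infty$, we
get $\cE=0$ almost everywhere on $[0,\kappa/(4C)]$. Repeating the argument finitely
many times covers $[0,s_0]$. Thus $\pi_{s,X}$ is the point mass at
$\bar f(s,X,\cdot)$ for every subsequential limit, and Theorem \ref{thm:euler}
follows.

\end{document}
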